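# Continuous globally dissipative Euler flows from smooth initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ initial velocities for the unforced three-dimensional incompressible Euler equations whose classical solutions blow up in finite time and then continue, in uncountably many ways, as continuous weak solutions which satisfy the local energy inequality and strictly lose kinetic energy. Such data approximate every smooth velocity in $C^\gamma$, $\gamma<1$. The dissipation takes place in a turbulent spot which grows out of the singular point. The main new tool is an iteration which lets the spot invade the surrounding fluid without a jump in the velocity.

## 1. Introduction

We study the Cauchy problem for
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad \operatorname{div}v=0\tag{1.1}$$
on $\mathbb T^3=\mathbb R^3/2\pi\mathbb Z^3$. Following [Is2, DK], a *globally dissipative Euler flow* is a distributional solution $v\in L^3_{t,x}$ which satisfies the local energy inequality
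$$\partial_t\frac{|v|^2}2+\operatorname{div}\Big(\Big(\frac{|v|^2}2+p\Big)v\Big)\le0 .\tag{1.2}$$
Every strong $L^3$ inviscid limit of suitable weak solutions of the Navier–Stokes equations obeys (1.2), cf. [DR]. Monotonicity of the total energy is much weaker, since it allows energy to vanish at one place and reappear at another.

Onsager's conjecture was proved in [Is1], and for solutions with decreasing energy in [BDSV]. Strictly dissipating solutions of (1.1)–(1.2) were found in $L^\infty$ by De Lellis and Székelyhidi [DS2], in $C^{1/15-}$ by Isett [Is2], in $C^{1/7-}$ by De Lellis and Kwon [DK], and in $B^{1/3-}_{3,\infty}$ by Giri, Kwon and Novack [GKN]. Large classes of data with non-unique solutions under the global energy inequality are given in [DRS, CZZ, Ar].

In all these works the initial velocity is rough. By weak–strong uniqueness [BDS], a globally dissipative flow with smooth data is classical and conserves energy until the classical solution breaks down. Breakdown from smooth data was recently established by OpenAI [OAI], see also [Zh], and on the torus by Alpöge, Buckmaster and Coiculescu [ABC], following the multiscale program of Córdoba and Martínez-Zoroa [CMZ]. One can therefore ask the dynamical form of Onsager's question. Can a smooth ideal flow start to dissipate by itself, in a way consistent with (1.2)? Does (1.2) select the continuation? We answer the first question positively and the second negatively.

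**Theorem 1.1.** *Let $v^\circ$ be a smooth solenoidal field on $\mathbb T^3$, $0<\gamma<1$ and $\epsilon>0$. There are a smooth solenoidal $v_0$ with $\|v_0-v^\circ\|_{C^\gamma}<\epsilon$, times $0<T_*<T<\epsilon$, and a globally dissipative Euler flow $v\in C([0,T]\times\mathbb T^3)$ with $v(0)=v_0$, such that:*

*(a) $v$ is smooth on $[0,T_*)\times\mathbb T^3$, and its vorticity is unbounded there;*

*(b) $\int|v(t,x)|^2dx$ is strictly decreasing on $[T_*,T]$;*

*(c) for $t>T_*$, outside a moving ball which shrinks to a point as $t\downarrow T_*$, the field $v$ is $C^1$ in $x$ and (1.2) is an equality.*

**Theorem 1.2.** *The datum $v_0$ can be chosen so that there are uncountably many such flows, with pairwise different energy profiles.*

We obtain no Hölder modulus for these flows after $T_*$, and we do not show that they are inviscid limits.

The following heuristic explains the main difficulty. Let $k$ be the kinetic energy of the fluctuations around a regular mean flow. Under (1.2), $k$ can be amplified by the strain and carried by a cubic current, but it cannot be created. The fluctuations must therefore spread from the singular point. If $v$ is continuous, they vanish at the edge of the turbulent region, so the current is $o(k)$ there. A smooth edge then cannot advance into the surrounding fluid, and by incompressibility the region would keep zero volume. We overcome this by repeatedly replacing a front with a more intricate one which covers the same ground at half the speed.

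## 2. Outline of the proof

We write $(\nabla v)_{ij}=\partial_jv_i$, use the operator norm on matrices, and denote the Leray projector by $\mathbb P$. Closures and boundaries are taken in $Q=(T_*,T]\times\mathbb T^3$. The following is a localized variant of the dissipative Euler–Reynolds flows of [Is2, DK].

**Definition 2.1 (Spots).** A *spot* is a tuple $(v,S,k,\varphi,D)$ of continuous fields on $Q$, with $S$ symmetric, which solves in distributions
$$\partial_tv+\operatorname{div}(v\otimes v+S)+\nabla p=0,\qquad\operatorname{div}v=0,\tag{2.1}$$
$$\partial_tk+\operatorname{div}(kv+\varphi)+S:\nabla v+D=0,\tag{2.2}$$
and has the following properties, where $Z=\{k>0\}$.

- For some $\alpha\in(0,\frac14]$, $v$ is bounded in $C^{1,\alpha}_x$ and $S$ in $C^{2,\alpha}_x$ on compact time intervals.
- $|S|\le k/4$ and $\operatorname{supp}S\subset Z$.
- $D>0$ in $Z$, while $D$ and $\varphi$ vanish outside $Z$.

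Let $V(t)$ be continuous and positive. The *front is slower than $V$* if for each $z=(t,x)\in\partial Z$ there is $\xi$ with $0<|\xi|<V(t)$ such that $(t-s,\,x-s(v(z)+\xi))\in Z$ for all small $s>0$.

**Proposition 2.2 (Ignition).** *Given $v^\circ,\gamma,\epsilon$, there are $0<T_*<T<\epsilon$ and $v\in C([0,T]\times\mathbb T^3)$ as follows. On $[0,T_*)$, $v$ is a smooth Euler flow with unbounded vorticity, and $\|v(0)-v^\circ\|_{C^\gamma}<\epsilon$. On $Q$, it is the velocity of a spot with $Z=\{|x-c(t)|<r(t)\}$, front slower than $V$, $k\le V^2$ and $|\varphi|\le Vk$. Here $c$ is $C^1$, and the continuous positive functions $r,V$ tend to $0$ as $t\downarrow T_*$.*

**Proposition 2.3 (Entrainment).** *Let a spot have front slower than $V$, let $\mathcal N$ be an open neighborhood of $\partial Z$, and let $\delta\in(0,1)$. There is a spot $(v',S',k',\varphi',D')$ with front slower than $V/2$ such that $\overline Z\subset Z'$, $\overline{Z'}\subset Z\cup\mathcal N$, $k'\ge k$, $D'\ge(1-\delta)D$, and*
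$$|v'-v|\le CV,\qquad k'-k+|S'-S|\le CV^2,\qquad|\varphi'-\varphi|\le CVk',$$
*with $C$ absolute. Outside $\mathcal N$ we have $S'=S$ and $|\nabla(v'-v)|\le\delta$.*

To a state $\mathbf z=(v,p,R,\varphi)$, with $R$ symmetric, we associate the conservative variables
$$\mathcal C(\mathbf z)=\big(v,\ v\otimes v+R+p\,\mathrm{Id},\ \mathcal E,\ (\mathcal E+p)v+Rv+\varphi\big),\qquad\mathcal E=\tfrac12(|v|^2+\operatorname{tr}R).$$
The map $\mathcal C$ is a polynomial bijection with polynomial inverse. A *null field* is a distributional solution $(w,U,\mathcal E,\mathcal F)$, with $U$ symmetric, of
$$\operatorname{div}w=0,\qquad\partial_tw+\operatorname{div}U=0,\qquad\partial_t\mathcal E+\operatorname{div}\mathcal F=0 .$$

**Proposition 2.4 (Convex integration).** *Let $(v,p,R,\varphi)$ be continuous on an open set $Z\subset(T_*,T)\times\mathbb T^3$, with $k=\frac12\operatorname{tr}R>0$ and $\frac k3\mathrm{Id}\le R\le k\,\mathrm{Id}$. Assume that $v$, $k$, $|\varphi|/k$ are bounded and $p\in L^1$. There are continuous $\hat v,\hat p$ on $Z$ with*
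$$|\hat v-v|\le C(k^{1/2}+|\varphi|/k),\qquad|\hat p-p|\le k,$$
*such that $\mathcal C(\hat v,\hat p,0,0)-\mathcal C(v,p,R,\varphi)$, extended by zero, is a null field on $(T_*,T)\times\mathbb T^3$.*

### 2.1. Proof of Theorem 1.1

Give index $0$ to the spot of Proposition 2.2 and apply Proposition 2.3 repeatedly. At step $j$ use the speed $2^{-j}V$, take $\delta=2^{-j-2}$, and take $\mathcal N\subset\{|x-c|<2r\}\setminus\overline{Z_{j-1}}$, where $Z_{-1}=\emptyset$.

The first four components of the spots converge uniformly to some $(v,S,k,\varphi)$. The pressures converge in $C_tL^2_x$. We have $\{k>0\}=Z:=\bigcup_jZ_j$, and
$$k^{1/2}+|\varphi|/k\le C2^{-j}V\quad\text{on }Z\setminus Z_j,\qquad j\ge-1.\tag{2.3}$$
The limit $v$ is $C^1$ in $x$ both in $Z$ and in $\{|x-c|>2r\}$, and $S$ is $C^2$ in $x$ in $Z$. Hence $p$ is continuous in $Z$, by interior elliptic regularity.

Multiply (2.1) by the velocity, add (2.2), and let $j\to\infty$. With $\mathcal E=\frac12|v|^2+k$ we get
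$$\partial_t\mathcal E+\operatorname{div}\big((\mathcal E+p)v+Sv+\varphi\big)=-D,\tag{2.4}$$
where $D\ge D_0/2$ is a measure supported in $\overline Z$. Set $R=S+\frac13(2k-\operatorname{tr}S)\mathrm{Id}$ and subtract $\frac13(2k-\operatorname{tr}S)$ from $p$. Then (2.1) and (2.4) hold with $R$ in place of $S$, and $\frac k3\mathrm{Id}\le R\le k\,\mathrm{Id}$.

Apply Proposition 2.4 in $Z\cap\{t<T\}$ and put $(\hat v,\hat p)=(v,p)$ elsewhere. For $T_*<t<T$ this pair solves (1.1), and the left side of (1.2) equals $-D$. By (2.3) and $\overline{Z_j}\subset Z$, the field $\hat v$ is continuous across $\partial Z$. It is continuous at $t=T_*$ because $V\to0$, so (1.1) and (1.2) extend across that time. Finally, $\int D_0\,dx>0$ for every $t>T_*$. Decreasing $T$ slightly completes the proof. ∎

### 2.2. Proof of Theorem 1.2

Let $\beta\ge0$, $\beta\not\equiv0$, be smooth and compactly supported in $Z_0\cap\{t<T\}$. Before defining $R$, replace $(k,\varphi)$ by $(k+\tau\beta,\varphi-\tau\beta v)$. Then (2.4) holds with $D-\tau\partial_t\beta$ in place of $D$, and this is at least $D_0/4$ for small $\tau\ge0$. The resulting flow has energy $\int(\frac12|v|^2+k+\tau\beta)\,dx$. ∎

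## 3. The singular flow

The singularity is built from superposed shear waves, each amplified by the previous one. We take this mechanism from [OAI]. That includes the geometry behind Lemma 5.1, the asymmetric wave profile which keeps $\nabla^2p$ bounded above, and the use of that bound to solve the linearized equations as a two-point problem in time.

We need more than the blow-up theorem, so we give a complete construction. We solve the *nonlinear* two-point problem, which lets us work with expansions of finite order. We also continue the flow past $T_*$, where each wave feeds energy to the spot and is then removed.

### 3.1. Induction scheme

In Sections 3–6, $\|\cdot\|_s$ is the $C^0_tC^s_x$ norm and constants are independent of $q$. A field is *$P$-tame* if its norms are bounded by $P^{C_s}$ for all $s$. For $q\ge q_0$, with $q_0$ large, set
$$\lambda_q=e^{q!},\quad\kappa_q=\frac1{(q+4)!},\quad\tau_q=\lambda_q^{-1/2},\quad t_{q_0}=\tfrac12,\quad t_{q+1}=t_q+\kappa_{q+1}^{-4}\tau_q,$$
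$$J_q=[t_q,t_{q+1}+4\tau_q],\qquad I_q=t_{q+1}+\tau_q[1,2],\qquad I_q'=t_{q+1}+\tau_q[3,4].$$
Then $\lambda_q=\lambda_{q+1}^{o(1)}$, $|J_q|=\lambda_q^{-1/2+o(1)}$ and $J_{q+1}\subset[t_{q+1},t_{q+1}+\tau_q/2]$. The intervals $J_q$ shrink to a point $T_*$, which precedes all $I_q$ and $I'_q$.

Let $\zeta_q$ be a fixed bump with values in $[0,1]$, rescaled to $I_q$, and let $d_q=\lambda_{q+2}^{-1/2}$. Define $d(t)$ for $t>T_*$ to be constant between the intervals $I_q$ and to grow on $I_q$ from $d_{q+1}$ to $d_q$, according to
$$\dot d=\sigma_q\zeta_qd.$$
The constant $\sigma_q$ is at most $\lambda_q^{2/3}$.

We construct smooth solenoidal fields $u_q$ on $[0,1]\times\mathbb T^3$ with flows $X_q$, $X_q(0)=\mathrm{id}$, which solve
$$\partial_tu_q+u_q\cdot\nabla u_q+\nabla p_q=f_q+g_q,\qquad f_q=-\operatorname{div}\sum_{i=q_0}^qS_i .$$
Let $c_q(t)=X_q(t,y_*)$. The label $y_*$, a constant $\mu_0>0$ and absolute exponents $A_s$ are fixed in Section 6. The inductive hypotheses are the following.

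**(H1)** The fields $u_q,\partial_tu_q,\nabla X_q,g_q$ have norms $\|\cdot\|_s\le\lambda_{q+1}^{A_s}$, and $\nabla^2p_q\le(3-2^{-q})\mathrm{Id}$. The force $g_q$ has zero spatial mean and vanishes for $t\notin\bigcup_{i<q}I_i'$.

**(H2)** Let $h=\lambda_q$ and $M(t)=\nabla u_q(t,c_q(t))$. On $J_q$ we have $|\dot M|\le h^3$. There is a $C^1$ orthonormal frame $e_i(t)$ on $J_q$ such that $M_{ij}=e_i\cdot Me_j$ and $\Omega_{ij}=e_i\cdot\dot e_j$ satisfy
$$|M_{21}-h|\le h^{2/3},\qquad|M_{12}-\mu|,\ |\Omega_{12}-\mu|,\ |M_{32}-\mu\beta|,\ |\Omega_{32}+\mu\beta|\le h^{-1/3}.$$
All entries other than $M_{21}$ are bounded by $h^{1/6}$. The constants $\mu,\beta$ satisfy $|\mu-\mu_0|\le\mu_0/2-2^{-q}$ and $0\le\beta\le\kappa_q^2$.

**(H3)** For $q_0\le i\le q$ we have $S_i=d(t)\zeta_i(t)\chi_i(x-x_i(t))N_i$. Here $\chi_i$ is a standard mollifier of radius $\lambda_{i+1}^{-2}$, $|x_i-c_i|\le\lambda_{i+1}^{-2}$, and $N_i$ is a constant symmetric matrix of norm $1$. On $\operatorname{supp}S_i$ we have $N_i:\nabla u_i\le-\lambda_i/2$.

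In particular $\|\nabla f_q\|_0\le1$.

**Proposition 3.1 (Inductive proposition).** *For each $s\ge3$ and all $q\ge q(s,\mu_0)$, a flow satisfying (H1)–(H3) has a successor satisfying them at level $q+1$, with:*

*(i) $\|u_{q+1}-u_q\|_0+\|c_{q+1}-c_q\|_0\le\lambda_{q+2}^{-3/4}$ and $\|u_{q+1}-u_q\|_1\le C\lambda_{q+1}$;*

*(ii) $\|(u_{q+1}-u_q)(t)\|_{C^s}\le\lambda_{q+2}^{-1}$ for $t\notin J_q$;*

*(iii) for $t\in I_q'$, $|g_{q+1}|\le\lambda_{q+2}^{-3/4}$ and $\operatorname{supp}g_{q+1}(t)\subset B(c_q(t),\lambda_{q+1}^{-2})$;*

*(iv) for $t\notin I_q'$, $\|(g_{q+1}-g_q)(t)\|_{C^s}\le\lambda_{q+2}^{-1}$, and $\operatorname{supp}g_{q+1}(t)$ lies within distance $\lambda_{q+2}^{-1}$ of $\operatorname{supp}g_q(t)$.*

*Moreover, let $v$ be the classical solution with nonconstant datum $v^\circ$, and let $u^\circ(t,x)=\epsilon_0v(\epsilon_0t,x)$ with $\epsilon_0$ small. There are $y_*,\mu_0$ such that, for every large $q_0$, some $u_{q_0}$ satisfies (H1)–(H3) and (i), with $u_{q_0-1}=u^\circ$.*

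### 3.2. Proof of Proposition 2.2

We may assume that $v^\circ$ is nonconstant. We take $\epsilon_0<\epsilon$, work with $u^\circ$, and undo the rescaling at the end. Apply Proposition 3.1 with $s\to\infty$ slowly as $q\to\infty$, and call the limits $u,c,f,g$.

Then $u$ is continuous, $\dot c=u(t,c)$, and $u$ is smooth in $x$ for $t\ne T_*$. For $t<T_*$ it solves the unforced equations, and $|\operatorname{curl}u(t_q,c_q(t_q))|\ge\lambda_q/2$ by (H2) and (ii). Interpolating in (i) shows that $\|u(0)-u^\circ(0)\|_{C^\gamma}\to0$ as $q_0\to\infty$.

Let $T=\sup J_{q_0}$ and $K_q=(\sup J_{q+1},\sup J_q]$. On $K_q$ we have
$$|\nabla u|\le C\lambda_{q+1},\qquad|u-u_q|+|c-c_q|\le2\lambda_{q+2}^{-3/4}.$$
Choose a smooth nondecreasing $r(t)$ equal to $8\lambda_{q+1}^{-2}$ on $[\inf I_q,\sup J_q]$, with $\dot r\le\lambda_{q+1}^{-1}$ on $K_q$. The $S_q$ and $g$ are supported in $B(c,r/2)$.

We first remove the torque of $g$. Let $\chi_r$ be a mollifier supported in $B(c,r/2)$, and put
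$$L(t)=-\int_{T_*}^t\!\int(x-c)\times g,\qquad w=\tfrac12\operatorname{curl}(\chi_rL),\qquad v=u+w,$$
with $w=0$ for $t\le T_*$. Since $\int w=0$ and $\int(x-c)\times w=L$, the field $g+\partial_tw$ is orthogonal to rigid motions. By Lemma A.1, $v$ solves (2.1) with $S=\sum_qS_q+S^{\rm err}$, where $S^{\rm err}$ is supported in $\overline{B(c,r/2)}$.

On $K_q\setminus I_q'$ we have $g=0$, $|L|\le Cd_{q+1}^{3/2}$ and $r^{-1}=d_{q+1}^{-o(1)}$. On $I'_q$ we have $|g|+|L|\le Cd_q^{3/2}$ and $r^{-1}=d_q^{-o(1)}$. In both cases
$$|w|+|\nabla w|+|S^{\rm err}|\le d^{5/4}.$$
Use (H3), and integrate by parts in $\int S_q:\nabla(v-u_q)$. On $K_q$ this gives
$$\mathcal W:=\int S:\nabla v\,dx\le d\zeta_q(1-\lambda_q/2)+o(d).$$

Take $m=C_1(2-t)d$ and apply Lemma A.2 to the balls $B(c,r)$. If $C_1$ is a large absolute constant, then $|S|\le k/4$. For large $q_0$,
$$\dot m+\mathcal W\le-C_1d+d\zeta_q(2C_1\sigma_q+1-\lambda_q/2)+o(d)<0,$$
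so $D>0$ inside the balls. On $K_q$, the quantities $|\varphi|/k$ and $k^{1/2}$, and the speed of the front relative to $v$, are at most $C\lambda_{q+1}^{-1}$. It remains to choose a continuous $V$ above these bounds which tends to zero at $T_*$. ∎

## 4. A two-point problem

The coercivity used here is the linearized form of Brenier's observation [Br] that an upper bound on $\nabla^2p$ makes an Euler flow minimize the action. Let $\mathcal X^s$ consist of the $\eta\in C^2([0,1];H^s)$ which vanish at $t=0,1$. Let $\mathcal Y^s$ consist of the pairs $(h,j)$, where $h\in C([0,1];H^s)$ is solenoidal and $j\in C^2([0,1];H^{s-1})$ has zero mean and vanishes at $t=0,1$.

**Lemma 4.1.** *Let $F$ be the gradient of a family of volume preserving diffeomorphisms. Assume that $F,\dot F,\ddot F,H$ are $P$-tame and $\xi\cdot H\xi\le6|\xi|^2$ for all $\xi$. Then, for $s\ge1$,*
$$\mathcal L\eta=\big(\mathbb P[F^\top(\ddot\eta+H\eta)],\ \operatorname{div}(F^{-1}\eta)\big)$$
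*is an isomorphism $\mathcal X^s\to\mathcal Y^s$, with $\|\mathcal L^{-1}\|\le P^{C_s}$.*

*Proof.* Write $\eta=F\zeta$. Subtracting $\nabla\Delta^{-1}j$ from $\zeta$ reduces us to $j=0$. On solenoidal $\zeta\in H^1_0((0,1);L^2)$, the associated bilinear form is bounded by $P^C$, and Poincaré's inequality in time gives
$$\iint|\dot\eta|^2-\eta\cdot H\eta\ \ge\Big(1-\frac6{\pi^2}\Big)\iint|\dot\eta|^2\ \ge P^{-C}\|\zeta\|^2_{H^1_tL^2}.$$
The Lax–Milgram lemma yields a unique solution. Solenoidal fields are invariant under translations, so difference quotients and induction on $s$ bound $\zeta$ in $H^1_tH^s$, with a factor $P^{C_s}$. The same argument inverts $\mathbb PF^\top F$ on solenoidal $H^s$ fields. The equation
$$\mathbb PF^\top F\ddot\zeta=h-\mathbb PF^\top(2\dot F\dot\zeta+\ddot F\zeta+HF\zeta)$$
then bounds $\ddot\zeta$, first in $L^2_tH^s$ and next in $C_tH^s$. ∎

**Lemma 4.2.** *Let $U$ be smooth and solenoidal, with flow $Y$ and $\|\nabla Y\|_0\le\Lambda$, $\Lambda\ge2$. Assume that $U,\partial_tU,f,g$ are $\Lambda$-tame and*
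$$\partial_tU+U\cdot\nabla U+\nabla\Pi=f+g+E,\qquad\nabla^2\Pi\le3\,\mathrm{Id},\quad\|\nabla f\|_0\le1,\quad\|E\|_3\le\delta\le\Lambda^{-C},$$
*with $C$ large. Then there is a smooth Euler solution $(u,p)$, with flow $X$ and force $f+\tilde g$, where $\tilde g=g\circ Y\circ X^{-1}$. The fields $u,\partial_tu,\nabla X,\tilde g$ are $\Lambda$-tame, and*
$$\|X-Y\|_s+\|u-U\|_s+\|\tilde g-g\|_s+\|\nabla^2(p-\Pi)\|_0\le\Lambda^{C_s}\delta^{1/2}.$$
*All exponents depend only on those in the tameness assumption.*

*Proof.* Each higher derivative of $Y$ solves a linear ODE with propagator $\nabla Y(t)\nabla Y(t')^{-1}$ and a source involving lower derivatives. Hence $F=\nabla Y$, $\dot F$ and $\ddot F$ are $\Lambda$-tame. For $X=Y+\eta$ define
$$\mathcal F(\eta)=\big(\mathbb P[\nabla X^\top(\ddot X-f\circ X-g\circ Y)],\ \det\nabla X-1\big).$$
If $a,b\in H^3$, then $\nabla a^\top b$ and its curl $\sum_i\nabla b_i\times\nabla a_i$ lie in $H^2$, so $\mathbb P(\nabla a^\top b)\in H^3$. Thus $\mathcal F:\mathcal X^3\to\mathcal Y^3$ is smooth, and each of its derivatives is bounded by a power of $\Lambda$ on the unit ball. Also $\|\mathcal F(0)\|\le\Lambda^C\delta$.

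Since $\mathbb P(\nabla\eta^\top b)=-\mathbb P(\nabla b^\top\eta)$, the differential at $0$ is $\mathcal L$, with $H=(\nabla^2\Pi-\nabla E^\top-\nabla f)\circ Y$. This $H$ is $\Lambda$-tame by the equation for $U$. Lemma 4.1 and the contraction principle give a zero with $\|\eta\|_{\mathcal X^3}\le\Lambda^C\delta$, unique in a ball of radius $\Lambda^{-C}$.

Now replace $Y$ by $Y(t,\cdot+z)$. By uniqueness the zero becomes $\eta(t,\cdot+z)$. By the implicit function theorem it depends smoothly on $z$, and differentiating in $z$ gives $\|\eta\|_{\mathcal X^s}\le\Lambda^{C_s}$. Interpolation improves this to $\Lambda^{C_s}\delta^{1/2}$.

The maps $X(t)$ have Jacobian $1$ and degree $1$, so they are diffeomorphisms. The equation $\mathcal F=0$ says that $u=\dot X\circ X^{-1}$ solves the forced Euler equations, with $\nabla p=f+\tilde g-\ddot X\circ X^{-1}$. The estimates follow from the chain rule. ∎

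## 5. Amplification along a trajectory

The wave vector and amplitude of a short wave obey [CC]
$$\dot\xi=-M^\top\xi,\qquad\dot a=\mathcal Aa,\qquad\mathcal A=-M+2|\xi|^{-2}(\xi\otimes\xi)M.\tag{5.1}$$
The product $\xi\cdot a$ is constant. When it vanishes, set $\Gamma=|\xi||a|$, $e_1'=\xi/|\xi|$, $e_2'=a/|a|$ and $e_3'=\pm e_1'\times e_2'$. Then
$$e_1'\cdot\dot e_2'=e_1'\cdot Me_2',\qquad e_3'\cdot\dot e_2'=-e_3'\cdot Me_2'.\tag{5.2}$$

**Lemma 5.1.** *Assume (H2) and let $P=\lambda_{q+1}$. For large $q$, (5.1) has a solution on $J_q$ with $\xi\cdot a=0$ such that:*

*(i) $1\le|\xi|\le P$ and $\xi\cdot Ma\ge\mu_0\Gamma/4$;*

*(ii) $\Gamma(t_{q+1})=P$ and $\Gamma\le CP$; for $t'\le t$, $\Gamma(t')\le2\Gamma(t)$, and the propagator of $\mathcal A$ from $t'$ to $t$ is bounded by $P^C\Gamma(t)/\Gamma(t')$;*

*(iii) at $t_{q+1}$, $\mu'=e_1'\cdot Me_2'$ satisfies $|\mu'-\mu|\le2^{-q-1}$ and $|e_3'\cdot Me_2'|\le\mu'\kappa_{q+1}^2$;*

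*(iv) $\Gamma\le\lambda_{q+2}^{-q}$ on $[t_q,t_q+\tau_q]$.*

*Proof.* Put $\kappa=\kappa_q$, $\omega=\sqrt{2\mu h}$ and $\nu=\omega/h$. Let $s=\omega(t-t_q)$, so that $s\le h^{o(1)}$ on $J_q$. In the frame $e_i$ write $\xi=(\xi_1,\nu\xi_2,\xi_3)$ and $a=(\nu a_1,a_2,\nu a_3)$. A prime on a scalar function means $d/ds$, and $\approx$ means equality up to $O(h^{-1/3+o(1)})$.

By (H2), $(\xi_1,\xi_2,\xi_3)$ solves the nilpotent system $\xi_1'=-\xi_2$, $\xi_2'=-\beta\xi_3$, $\xi_3'=0$, with coefficient errors $O(h^{-1/3})$. Starting from $(1,-\kappa,1)$ we get
$$(\xi_1,\xi_2,\xi_3)\approx(\ell,-\ell',1),\qquad\ell=1+\kappa s+\tfrac12\beta s^2,\qquad|\xi|\approx L:=\sqrt{1+\ell^2}.$$
Since $\ell'^2=\kappa^2+2\beta(\ell-1)\le3\kappa^2L$ and $LL'=\ell\ell'$, we have
$$L'^2=2\beta\ell+O(\kappa^2),\qquad LL''=\beta\ell+O(\kappa^2).\tag{5.3}$$

Take $a_2(0)>0$ and let $r=-a_1/a_2$. As long as $r$ is bounded, the constraint $\xi\cdot a=0$ gives $a_3/a_2\approx\ell r+\ell'$. Also $Ma/a_2=(b_1,\omega b_2,b_3)$ with $(b_1,b_2,b_3)\approx(\mu,-r,\mu\beta)$. Using $\nu\omega=2\mu$, we find
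$$\frac{\xi\cdot Ma}{a_2}\approx\mu(\ell+\beta+2\ell'r),\qquad\frac{a_2'}{a_2}\approx r,\qquad\frac{a_1'}{a_2}\approx-1+\frac{\ell(\ell+\beta+2\ell'r)}{L^2}.$$
Hence $L^2(r'+r^2)\approx1-\beta\ell-2LL'r$. By (5.3), the function $z=Lr+L'/2$ satisfies
$$Lz'=1-z^2+O(\kappa^2).$$
Choose $z(0)=1$. By comparison, $z=1+O(\kappa^2)$ on all of $J_q$. In particular $r$ stays bounded and $\ell'r=O(\kappa)$.

It follows that $e_1'\cdot Me_2'=\mu(\ell+O(\kappa))/L$, which proves (i). Expanding the determinant and using (5.3),
$$\frac{\pm\det(\xi,a,Ma)}{\mu a_2^2}\approx2L^2r^2+2LL'r+\beta\ell-1=2z^2-1+O(\kappa^2).$$
Thus $|e_3'\cdot Me_2'|\le C/L$. At $t_{q+1}$ we have $L\ge\kappa s\ge C^{-1}\kappa_{q+1}^{-3}$, and (iii) follows.

Next, $\Gamma/(La_2)\approx1$ and $(\log La_2)'\approx(z+L'/2)/L$, so $(\log La_2)'\in[1/(2L),2]$. Since $L\le3$ for $s\le1/\kappa$, the function $\Gamma$ grows by a factor at least $e^{1/(C\kappa)}$ between $t_q+\tau_q$ and $t_{q+1}$. Normalizing $\Gamma(t_{q+1})=P$ gives (iv) and the bounds on $\Gamma$ in (ii).

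Finally let $\dot b=\mathcal Ab$, with components $b_i$ in the frame $e_i'$. The quantity $|\xi|b_1$ is constant. The derivative of $\det(\xi,a,b)=\pm\Gamma b_3$ is linear in $b$, and it vanishes when $b\perp\xi$ because $\operatorname{tr}M=0$. It is therefore $O(h\Gamma|b_1|)$. The derivative of $b_2/|a|$ vanishes for $b=a$, so it is $O(h(|b_1|+|b_3|)/|a|)$. Integrating these relations in order, and using that $\Gamma$ is almost increasing, bounds the propagator. ∎

## 6. Construction of the velocity correction: proof of Proposition 3.1

We drop the index $q$ from $u,p,X,c$. Set $P=\lambda_{q+1}$, $\varepsilon=\lambda_{q+2}^{-1}$ and $D_t=\partial_t+u\cdot\nabla$. Fix a large integer $N$ depending on $s$. We write $\mathcal O(b)$ for a quantity bounded by $P^Cb$, where $C$ may depend on $N$ and on the number of derivatives. Recall that $P^C=\varepsilon^{-o(1)}$.

### 6.1. The principal wave

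Take $(\xi,a)$ from Lemma 5.1. Let $D_t\phi=0$, where $\phi(t_q,x)$ is $\xi(t_q)\cdot(x-c(t_q))$ times a fixed cutoff equal to $1$ near $c(t_q)$. Then $\Xi=\nabla\phi$ is $P$-tame and equals $\xi$ along $c$.

Let $\mathcal T$ be the tube swept during $J_q$ by the ball $B(c(t_q),\varrho)$, where $\varrho=P^{-C}$ with $C$ large. In $\mathcal T$, define $\mathcal A$ by (5.1) with $\nabla u,\Xi$ in place of $M,\xi$. This changes $\mathcal A$ by at most $P^{C'}\varrho$, with $C'$ independent of $\varrho$. By Duhamel's formula, the propagator bound of Lemma 5.1(ii) holds along every trajectory in $\mathcal T$.

Call a field supported in $\mathcal T$ *weighted* if its quotient by $\Gamma(t)$ is $P$-tame. Differentiating in the Lagrangian label shows that $D_tb=\mathcal Ab+b_0$, with weighted source and weighted data at $t_q$, has a weighted solution.

Let $D_tA=\mathcal AA$ and $A(t_q)=\chi a(t_q)$. Here $0\le\chi\le1$ is a cutoff on $B(c(t_q),\varrho)$ equal to $1$ at the center. Then $A$ is weighted, $A=a$ along $c$, and for small $\varrho$
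$$\Xi\cdot A=0,\qquad|\Xi||A|\le CP,\qquad\Xi\cdot\nabla u\,A\ge0,\qquad\mathcal T\subset\{|x-c|\le P^{-3}\}.$$
Let $\psi$ be odd and $1$-periodic, with $\psi'(0)=1$, $-\delta\le\psi'\le1$ and $\|\psi\|_j\le C_j\delta^{-j}$. Choose $\delta=P^{-C}$ so that
$$2\delta\,\Xi\cdot\nabla u\,A\le P^{-1}.\tag{6.1}$$

### 6.2. Higher order terms

We seek $W=\sum_{n=1}^N\varepsilon^nV_n(t,x,\theta)$ and a pressure $\sum\varepsilon^n\pi_n$, to be evaluated at $\theta=\phi/\varepsilon$. A bar or $\langle\cdot\rangle$ denotes the mean in $\theta$, and a tilde the remainder. At order $n$ the Euler equations for $u+W$ read
$$\Xi\cdot\partial_\theta V_n=-\operatorname{div}V_{n-1},\tag{6.2}$$
$$(D_t+\nabla u)V_n+\nabla\pi_n+\Xi\,\partial_\theta\pi_{n+1}=G_n:=-\sum_{i+j=n}V_i\cdot\nabla V_j-\sum_{\substack{i+j=n+1\\ i\ge2}}(\Xi\cdot V_i)\partial_\theta V_j .\tag{6.3}$$
By (6.2), $\bar G_n=-\operatorname{div}\sum_{i+j=n}\langle V_i\otimes V_j\rangle$. We start with
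$$V_1=A\psi(\theta),\qquad\pi_1=0,\qquad\partial_\theta\pi_2=-2|\Xi|^{-2}(\Xi\cdot\nabla u\,A)\psi .$$
Let $\vartheta(t)\in[0,1]$ be a cutoff at scale $\tau_q$, supported in the interior of $J_q$ and equal to $1$ on $[t_q+\tau_q,\inf I'_q]$. For $n\ge2$ we proceed in two steps.

*The mean part.* On $[0,1]$ we solve the following modification of the mean of (6.3):
$$(D_t+\nabla u)\bar V_n+\nabla\bar\pi_n=-\operatorname{div}\sum_{i+j=n}\big(\bar V_i\otimes\bar V_j+\vartheta\langle\tilde V_i\otimes\tilde V_j\rangle\big)-\eta_n\cdot\nabla g_q .$$
Here $\eta_n$ is solenoidal and $\bar V_n=D_t\eta_n-\nabla u\,\eta_n$, which is solenoidal too. Since $D_t\nabla u+(\nabla u)^2=\nabla(f_q+g_q-\nabla p)$, this is the problem of Lemma 4.1 for $\eta_n\circ X$, with $H=(\nabla^2p-\nabla f_q)\circ X$.

*The oscillating part.* Equation (6.2) determines $\nu_n=\Xi\cdot\tilde V_n$. Therefore $B_n=\tilde G_n-\nabla\tilde\pi_n$ is now known. On $J_q$ set
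$$\partial_\theta\pi_{n+1}=|\Xi|^{-2}\big(\Xi\cdot B_n-D_t\nu_n-2\,\Xi\cdot\nabla u\,\tilde V_n\big).$$
The oscillating part of (6.3) becomes
$$D_t\tilde V_n=\mathcal A\tilde V_n+B_n-|\Xi|^{-2}(\Xi\cdot B_n-D_t\nu_n)\Xi .$$
We solve it with data $\nu_n\Xi/|\Xi|^2$ at $t_q$. The constraint $\Xi\cdot\tilde V_n=\nu_n$ is then propagated.

Every term of the source contains an oscillating factor. By induction, $\tilde V_n,\partial_t\tilde V_n,\tilde\pi_{n+1}$ are weighted in $(x,\theta)$, while $\bar V_n,\partial_t\bar V_n,\bar\pi_n,\eta_n$ are $P$-tame.

### 6.3. Cutoff and regularization

Evaluate at $\theta=\phi/\varepsilon$ and put
$$U^0=u+\bar W+\vartheta\tilde W,\qquad\Pi=p+\sum_{n\le N}\varepsilon^n\bar\pi_n+\vartheta\sum_{n\le N+1}\varepsilon^n\tilde\pi_n .$$
Up to errors which are $\mathcal O(\varepsilon^{N-j})$ in $C^j$, we have $\operatorname{div}\tilde W=0$ and
$$\partial_tU^0+U^0\cdot\nabla U^0+\nabla\Pi=f_q+\Big(g_q-\sum_{n\ge2}\varepsilon^n\eta_n\cdot\nabla g_q\Big)+\Big(\dot\vartheta\tilde W-\vartheta(1-\vartheta)\operatorname{div}(\tilde W\otimes\tilde W)\Big).$$
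On $[t_q,t_q+\tau_q]$ the last bracket is another such error, by Lemma 5.1(iv). On $I_q'$ it is $\mathcal O(\varepsilon)$ and supported in $\mathcal T$. Its mean is $\mathcal O(\varepsilon^N)$, because $\int\tilde W=-\int(x-c)\operatorname{div}\tilde W$, and we remove that mean with a bump in $\mathcal T$. Let $g^0$ be the sum of this force on $I'_q$ and the first bracket. It has zero mean.

Let $\rho$ be a standard mollifier of radius $\varepsilon^2$, and define
$$\mathcal S=\mathrm{Id}-(\mathrm{Id}-\rho*)^N,\qquad U=\mathbb P\mathcal SU^0,\qquad g=\mathcal Sg^0 .$$
We have $\|\mathcal Sb\|_j\le2^NC_j\varepsilon^{-2j}\|b\|_0$. So, for large $q$, the fields $U,\partial_tU,g$ are $\varepsilon^{-1}$-tame with **absolute** exponents, independent of $N$ and of the exponents in (H1).

We also have $\|b-\mathcal Sb\|_j\le C\varepsilon^{2N}\|b\|_{j+N}$. Since $U^0,\partial_tU^0,g^0$ are $\mathcal O(\varepsilon^{-j})$ in $C^j$, it follows that
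$$\|U-U^0\|_j+\|\partial_t(U-U^0)\|_j+\|g-g^0\|_j=\mathcal O(\varepsilon^{N-j-2}).\tag{6.4}$$
The leading terms give
$$\nabla U=\nabla u+\vartheta\psi'A\otimes\Xi+\mathcal O(\varepsilon),\qquad\nabla^2\Pi=\nabla^2p-2\vartheta\psi'(\Xi\cdot\nabla u\,A)\frac{\Xi\otimes\Xi}{|\Xi|^2}+\mathcal O(\varepsilon).\tag{6.5}$$
By (6.1), $\nabla^2\Pi\le\nabla^2p+2P^{-1}\mathrm{Id}$.

### 6.4. The flow of $U$

Write the flow as $Y=X\circ Z$ and let $\phi_0=\phi(0,\cdot)$. The pair $(Z,\phi_0(Z)/\varepsilon)$ solves an ODE in $(y,\theta)$ whose right side is
$$\big(\nabla X^{-1}(U-u),\ \varepsilon^{-1}\Xi\cdot(U-u)\big).$$
Here the Eulerian fields are evaluated at $X(t,y)$, and $\theta$ is kept as an independent variable in $\tilde W$. Since $\Xi\cdot V_1=0$, this right side is $\mathcal O(\varepsilon)$ in $C^1_{y,\theta}$. Its flow is therefore $\mathcal O(\varepsilon)$-close to the identity in $C^1$. Hence $\nabla Y=\mathcal O(1)$, and $x_{q+1}(t):=Y(t,y_*)$ satisfies
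$$|x_{q+1}-c|+\varepsilon^{-1}|\phi(t,x_{q+1})|=\mathcal O(\varepsilon).\tag{6.6}$$

### 6.5. Conclusion

Define $S_{q+1}$ as in (H3), with $N_{q+1}=-(e_1'\otimes e_2'+e_2'\otimes e_1')(t_{q+1})$. For large $q$ we have $\|S_{q+1}\|_4\le\varepsilon^N$. Lemma 4.2 thus applies to $(U,\Pi,f_{q+1},g)$, with $\Lambda=\varepsilon^{-1}$ and $\|E\|_3\le\varepsilon^{N/2}$. It produces $u_{q+1},p_{q+1},g_{q+1}$, and its absolute exponents define the $A_s$.

Choose $N$ so that the errors in that lemma and in (6.4) are at most $\varepsilon^3$ in $C^s$. Then (H1) and (i)–(iv) follow from the bounds above. Indeed $\bar W=\mathcal O(\varepsilon^2)$ in every $C^j$, and $\mathcal S$ enlarges supports by at most $N\varepsilon^2$.

By (6.5) and (6.6),
$$\nabla u_{q+1}(t,x)=M(t)+\Gamma(t)\,e_2'\otimes e_1'+\mathcal O(\varepsilon)\qquad\text{for }t\in J_{q+1},\ |x-x_{q+1}(t)|\le\varepsilon^2 .$$
This region contains $c_{q+1}$. We have $|M|+|\dot e_i'|+|\dot\Gamma|/\Gamma\le Ch$ and $|\dot M|\le h^3$, with $h=P^{o(1)}$. Hence $M$, $e_i'$ and $\Gamma/P$ vary on $J_{q+1}$ by at most $P^{-1/2+o(1)}$.

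Choose the sign of $e_3'$ so that $\beta'=(e_3'\cdot Me_2')(t_{q+1})/\mu'\ge0$. Then (5.2) and Lemma 5.1(iii) give the frame conditions in (H2), and (H3) also follows. Finally, along $c_{q+1}$ the gradient has derivative $-(\nabla u_{q+1})^2-\nabla^2p_{q+1}+\nabla f_{q+1}$. The same identity at level $q$ gives $|\nabla^2p|\le2h^3$ along $c$. By (6.5), the derivative is thus at most $CP^2\le P^3$.

### 6.6. The first step

Choose $y_*$ with $M_0=\nabla v^\circ(y_*)\ne0$. Since $\operatorname{tr}M_0=0$, some unit vector $e_2'$ is not an eigenvector of $M_0$. For small $\epsilon_0$, the flow $u^\circ$ has $\nabla^2p\le\mathrm{Id}$ on $[0,1]$, and $M(t)=\epsilon_0(M_0+O(\epsilon_0))$.

Write the component of $M(\frac12)e_2'$ orthogonal to $e_2'$ as $\mu_0e_1'$, with $\mu_0>0$ and $|e_1'|=1$. Solve (5.1) with $\xi(\frac12)=2e_1'$ and $a(\frac12)=\frac12\lambda_{q_0}e_2'$. Then Lemma 5.1(i)–(iii) hold on $[0,1]$, with $\mu'=\mu=\mu_0$ and $\beta'=0$. Repeat Sections 6.1–6.5 with $q=q_0-1$, with $[0,1]$ in place of $J_q$, and with $\vartheta\equiv1$. Property (iv) of Lemma 5.1 is not needed. ∎

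## 7. Entrainment: proof of Proposition 2.3

We send small turbulent seeds ahead of the front. A seed stretches into a needle, absorbs a thin layer of fluid, and then reverses its motion exactly. All particles return to their places, but those near the far end of the needle have been absorbed, and the seed can start again from there. The use of fast potential flows for which the ambient vorticity is a perturbation is familiar from control theory [Co, GH].

The notation of Sections 3–6 is no longer in force. For a family of embeddings $G_t$ of the closed unit ball, we call $\partial_tG_t\circ G_t^{-1}$ its *velocity*. The outer normal of $G_t(B_1)$ is $n$.

### 7.1. One stroke

**Lemma 7.1.** *There are $\rho>0$, $\sigma<1$, a smooth field $\mathcal M(s,y)$ on $[0,1]\times\mathbb R^3$ and a smooth family of invertible affine maps $\mathcal G_s$ such that:*

*(i) $\mathcal M$ is compactly supported in $0<s<\frac34$, $\mathcal M(\frac34-s)=-\mathcal M(s)$, and each $\mathcal M(s)$ is orthogonal to rigid motions;*

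*(ii) for $s\le\frac78$, $\mathcal G_s(B_\sigma)$ contains $\operatorname{supp}\mathcal M(s)$ and a fixed neighborhood of $0$;*

*(iii) $\mathcal G_0(y)=\rho y$ and $\mathcal G_1(y)=e_1+\rho y$;*

*(iv) the velocity $g$ of $\mathcal G_s$ satisfies $(g-\mathbb P\mathcal M)\cdot n\le\frac1{10}$ on $\partial\mathcal G_s(B_1)$.*

*Proof.* Let $\rho_0$ be small. Let $\ell(s)$ increase from $\rho_0$ to $2$ on $[0,\frac14]$, be constant near both ends, and satisfy $\ell'\le10$. Put
$$A_s=\operatorname{diag}(\ell,\rho_0^{3/2}\ell^{-1/2},\rho_0^{3/2}\ell^{-1/2}),\qquad\Omega_s=A_sB_1 .$$
The volume of $\Omega_s$ is constant. Let $\Phi$ be the decaying harmonic function outside $\Omega_s$ whose normal derivative is the normal speed of $\partial\Omega_s$, extended smoothly inside. Then $\int\Delta\Phi=0$. By Lemma A.1 there is $\mathcal M$ supported in $\overline{\Omega_s}$ with $\operatorname{div}\mathcal M=-\Delta\Phi$, so $\mathbb P\mathcal M=\nabla\Phi$ outside $\Omega_s$. Averaging over coordinate reflections makes $\mathcal M$ orthogonal to rigid motions. Set $\mathcal M=0$ on $[\frac14,\frac12]$ and extend it by (i).

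The velocity of $A_s$ has a solenoidal extension which is bounded uniformly in $\rho_0$ and supported in $A_sB_2$. To see this, push forward by $A_s$ a fixed extension of $(y_1,-y_2/2,-y_3/2)$, multiplied by $\ell'/\ell$. Potential flow minimizes the energy for given normal velocity, so $\|\nabla\Phi\|^2_{L^2(\mathbb R^3\setminus\Omega_s)}\le C\rho_0^3$. By harmonicity, $\nabla\Phi\to0$ uniformly away from the segment $[-2,2]e_1$ as $\rho_0\to0$.

We define $\mathcal G_s$ in four phases.

1. On $[0,\frac14]$ take $\mathcal G_s=(1+\delta)A_s$, and put $\rho=(1+\delta)\rho_0$. Then (iv) holds for small $\delta$, by continuity.
2. On $[\frac14,\frac12]$ increase the semi-axes to $(2.01,\,0.01,\,0.01)$, at speed below $\frac1{10}$.
3. On $[\frac12,\frac78]$ keep this ellipsoid fixed. Here (iv) holds if $\rho_0$ is small.
4. On $[\frac78,1]$ contract it homothetically towards its interior point $e_1$ until its size is $O(\rho)$. Then deform it into $e_1+\rho B_1$ at speed $O(\rho)$. ∎

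### 7.2. Repeated strokes in an ambient flow

**Lemma 7.2.** *Let $(v,S)$ solve (2.1) on $[a,T]$, with the regularity of Definition 2.1. Let $\xi\neq0$ and $\dot\gamma=v(t,\gamma)+\xi$ on $[a,b]\subset[a,T]$. Assume that the graph $\Sigma$ of $\gamma$ misses $\operatorname{supp}S$ and that $\int_a^b|\nabla v(t,\gamma)|\,dt\le1$. Put $r=|\xi|(b-a)/l$, with $l$ a large integer.*

*Then there are a solution $(u,S+S^*)$ of (2.1) of the same regularity with $u(a)=v(a)$, a $C^1$ family of volume preserving diffeomorphisms $\Psi_t$, and a piecewise $C^1$ family of affine maps $G_t$, $t\in[a,b]$, with the following properties. The constants $C$ are absolute, and limits refer to $r\to0$.*

*(i) $|u-v|\le C|\xi|$, and $u-v\to0$ in $C^{1,\alpha/2}_x$ uniformly outside any neighborhood of $\Sigma$.*

*(ii) $\Psi-\mathrm{id}$ is compactly supported in $a<t<b$, within distance $o(1)$ of $\Sigma$. Moreover $|\Psi-\mathrm{id}|\le Cr$, $|\nabla\Psi|\le C$, and $\partial_t\Psi+\nabla\Psi\,v-u\circ\Psi\to0$ uniformly.*

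*(iii) $G_t(B_1)$ lies within $o(1)$ of $\gamma(t)$ and has semi-axes in $[r/C,Cr]$. We have $G_a(y)=\gamma(a)+\rho ry$ and $G_b(y)=G_b(0)+\rho ry$. If $g$ is the velocity of $G_t$, then $|g-u|+r|\nabla u|\le C|\xi|$ on $G_t(B_1)$, and $(g-u)\cdot n\le|\xi|/8$ on its boundary.*

*(iv) $S^*$ is supported in $\{a<t<b,\ x\in G_t(\overline{B_\sigma})\}$, $|S^*|\le C|\xi|^2$, and $\big|\int_a^t\!\int S^*:\nabla u\big|\le C|\xi|^2r^3$ for all $t$.*

*Proof.* **Step 1. The equations.** Rotate the objects of Lemma 7.1 so that $e_1=\xi/|\xi|$. Divide $[a,b]$ into $l$ strokes of duration $r/|\xi|$, and let $s\in[0,1]$ be the rescaled time in a stroke. The unknowns are a solenoidal field $w$, a center $c(t)$ and $\mathbf m=(m',m'')\in\mathbb R^6$. With $y=(x-c)/r$ put
$$M=M^0+M^1,\qquad M^0=|\xi|\mathcal M(s,y),\qquad M^1=(m'+m''\times y)\chi(y),\qquad u=w+\vartheta\,\mathbb PM.$$
Here $\chi\ge0$ is a radial bump in the neighborhood of Lemma 7.1(ii). The cutoff $\vartheta$ equals $1$ for $s\le\frac34$ and $0$ for $s\ge\frac78$. Write $\dot M=(\partial_t+\dot c\cdot\nabla)M$. We impose
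$$\partial_tw+\operatorname{curl}w\times u+\nabla\pi=-\operatorname{div}S-\dot\vartheta M,\qquad\dot c=w(t,c),\tag{7.1}$$
$$F:=\dot M+\operatorname{curl}M\times(u-\dot c)\quad\text{is orthogonal to rigid motions}.\tag{7.2}$$
Condition (7.2) is an ODE for $\mathbf m$. Initially $w=v$ and $c=\gamma(a)$. Each stroke starts with $\mathbf m=0$, and at its end we replace $c$ by $c+re_1$. After time $b$ we set $M=0$.

Adding the equations shows that $u$ solves the Euler equations with force $-\operatorname{div}S+\vartheta F$. Let $G_t=c+r\mathcal G_s$. By (7.2) and Lemma A.1, $\vartheta F=-\operatorname{div}S^*$, with $S^*$ supported as in (iv).

For fixed $r$, (7.1) is the Euler equation with an additional smooth drift and force, coupled to an ODE. The usual Lagrangian fixed point argument in $C^{1,\alpha}$ [MB, Chapter 4] solves it as long as $\|\operatorname{curl}w\|_{C^\alpha}$ and $\mathbf m$ stay bounded. We need bounds uniform in $r$.

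**Step 2. Removing the fast motion.** Let $\langle y\rangle=1+|y|$. Cut off the Biot–Savart vector potential of $\mathbb P_{\mathbb R^3}M^0$ at distance $\sqrt r$ from $c$. This gives a solenoidal $W$, supported in $B(c,\sqrt r)$, with
$$|\nabla^jW|\le C_j|\xi|r^{-j}\langle y\rangle^{-3-j},\qquad\|\mathbb PM^0-W\|_{C^2}\le C|\xi|\sqrt r.$$
Let $\Psi_t$ be the flow of $W$ in the frame moving with $c$. By Lemma 7.1(i), $\Psi$ is even about $s=\frac38$ in that frame, and it is the identity for $s\ge\frac34$. Also $|\nabla^j(\Psi-\mathrm{id})|\le C_jr^{1-j}\langle y\rangle^{-3-j}$. With $\omega=\operatorname{curl}w$, define
$$\tilde\omega=\nabla\Psi^{-1}\,\omega\circ\Psi,\qquad\tilde u=\dot c+\nabla\Psi^{-1}(u-W-\dot c)\circ\Psi,$$
where $\nabla\Psi^{-1}$ is the inverse matrix. Then $\partial_t\Psi+\nabla\Psi\,\tilde u=u\circ\Psi$, and
$$\partial_t\tilde\omega+\operatorname{curl}(\tilde\omega\times\tilde u)=-\operatorname{curl}(\operatorname{div}S+\dot\vartheta M^1).\tag{7.3}$$
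Indeed $\Psi=\mathrm{id}$ on $\operatorname{supp}S$ and whenever $\dot\vartheta\ne0$.

We argue by continuity in time. Assume that $\|\tilde\omega\|_{C^\alpha}\le N$, that $|\mathbf m|\le1$, and that $c$ stays a fixed distance away from $\operatorname{supp}S$. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on $N,v,S,\xi$.

Let $\Lambda=\sup_{B(c,\sqrt r)}|\tilde\omega|$. The difference $\omega-\tilde\omega$ is supported in $B(c,\sqrt r)$, and
$$|\omega-\tilde\omega|\le C\Lambda\langle y\rangle^{-4}+O(r^\alpha),\qquad r^\alpha[\omega-\tilde\omega]_\alpha\le C\Lambda+O(r^\alpha).$$
Let $\mathcal K=\operatorname{curl}(-\Delta)^{-1}$, $z=\mathcal K(\omega-\tilde\omega)$ and $\tilde w=w-z$, so that $\operatorname{curl}\tilde w=\tilde\omega$. Splitting the singular integral at distance $r$ gives
$$\|z\|_{C^0}=o(1),\qquad\|\nabla z\|_{C^0}\le C\Lambda+o(1).\tag{7.4}$$
Since $\|\omega-\tilde\omega\|_{L^1}=O(r^{3/2+\alpha})$, we also have $\nabla z=O(r^{\alpha/2})$ in $C^\alpha$ outside $B(c,2\sqrt r)$. In particular $\nabla w=O(1)$ and $[\nabla w]_\alpha=O(r^{-\alpha})$.

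**Step 3. The momenta.** Test (7.2) with $\mathfrak r=a'+a''\times y$. The field $M^0$ is orthogonal to $\mathfrak r$. So is $\operatorname{curl}M\times\mathbb P_{\mathbb R^3}M$, being the divergence of a symmetric tensor which decays like $|y|^{-6}$. On $\operatorname{supp}M$ we have $\mathbb PM-\mathbb P_{\mathbb R^3}M=O(r^3)$. Therefore
$$r^3(c_1\dot m'\cdot a'+c_2\dot m''\cdot a'')=-\int(\mathfrak r\times\operatorname{curl}M)\cdot(w-\dot c)+O(r^5),\tag{7.5}$$
with absolute $c_1,c_2>0$. Hence $\dot{\mathbf m}=O(1)$ and $\mathbf m=O(r)$. Together with Step 2 this yields
$$\tilde u-\dot c=O(r\langle y\rangle),\qquad\nabla\tilde u=O(1),\qquad[\nabla\tilde u]_\alpha=O(r^{-\alpha}).\tag{7.6}$$
Moreover $\tilde u-\tilde w=o(1)$ uniformly, and in $C^{1,\alpha}$ outside $B(c,2\sqrt r)$.

The reversal of the stroke gives a better bound at its end:
$$\mathbf m=O(r^2|\log r|)\qquad\text{for }s\ge\tfrac34.\tag{7.7}$$
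To see this, note first that $M^1$ and the remainder in (7.5) contribute $O(r^2)$ to $\mathbf m$. The field $\zeta=\mathfrak r\times\operatorname{curl}M^0$ has zero mean, since $\int M^0=0$. Thus
$$\int\zeta\cdot(w-\dot c)=\int\Theta\cdot\tilde\omega,\qquad\Theta=\nabla\Psi^\top(\mathcal K\zeta)\circ\Psi,\qquad\nabla\Theta=O(r^{-1}\langle y\rangle^{-4}).$$
In the moving frame $\Theta$ is odd about $s=\frac38$. Its time primitive $\Upsilon$ therefore vanishes at $s=0$ and at $s=\frac34$, and $\nabla\Upsilon=O(\langle y\rangle^{-4})$. Integrate by parts in time and use (7.3) and (7.6):
$$\Big|\iint\Theta\cdot\tilde\omega\Big|=\Big|\iint\operatorname{curl}\Upsilon\cdot\big(\tilde\omega\times(\tilde u-\dot c)+\operatorname{div}S\big)\Big|=O\Big(r^2\!\int_{\mathbb T^3}\langle y\rangle^{-3}dx\Big)=O(r^5|\log r|).$$
This proves (7.7). Consequently $\|\dot\vartheta\operatorname{curl}M^1\|_{C^\alpha}=O(r^{-\alpha}|\log r|)$.

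**Step 4. Closing the estimate.** By (7.1), $w$ solves the same equation as $v$, up to a force which is $O(r^{3/2})$ in $L^2$. The energy estimate gives $w-v\to0$ in $L^2$. By (7.4) and interpolation, $\tilde w-v\to0$ in $C^{1,\alpha/2}$. Hence $\tilde u-v\to0$ uniformly, and $c-\gamma\to0$ by Gronwall's inequality.

Let $x(t)$ be a trajectory of $\tilde u$. By (7.6) and the jumps of $c$, the quantity $(x-c)\cdot e_1$ decreases by at least $r/2$ per stroke while $x$ is within a small fixed distance of $c$. Hence the total time which $x$ spends in $B(c,2\sqrt r)$ is $O(\sqrt r)$.

For two trajectories consider
$$\mathcal H=|\tilde\omega(x)|+\frac{|\tilde\omega(x)-\tilde\omega(x')|}{|x-x'|^\alpha}.$$
When both are outside $B(c,2\sqrt r)$, or when $t>b$, equation (7.3) and the Schauder estimate for $\tilde w$ give $\dot{\mathcal H}\le C_v(1+\|\tilde\omega\|_{C^\alpha})$. Here $C_v$ depends on $v$ and $S$ but not on $N$, because $\nabla\tilde w$ is uniformly close to $\nabla v$. At the remaining times, $\dot{\mathcal H}=O(r^{-\alpha}|\log r|)$. Therefore
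$$\|\tilde\omega(t)\|_{C^\alpha}\le C_v+C_v\int_a^t\|\tilde\omega\|_{C^\alpha}+O(r^{1/2-\alpha}|\log r|).$$
Taking $N$ large and then $r$ small improves all three assumptions. This proves existence on $[a,T]$, and also (i) and (ii). On $G_t(B_1)$ we have $u=\dot c+\mathbb P_{\mathbb R^3}M^0+O(r)$, so (iii) follows from Lemma 7.1.

**Step 5. The work.** We have $|F|\le C|\xi|^2/r$, whence $|S^*|\le C|\xi|^2$. By (7.2),
$$\int S^*:\nabla u=\int\vartheta F\cdot(u-\dot c)=\frac12\frac d{dt}\|\vartheta\mathbb PM\|_{L^2}^2+\vartheta\int\dot M\cdot(w-\dot c)+O(r^4).$$
Here $\|\mathbb PM\|^2_{L^2}\le C|\xi|^2r^3$. By (7.4) and Step 4, the middle term is at most $C|\xi|^2r^3(|\nabla v(t,\gamma)|+o(1))$. Integration in time proves (iv). ∎

### 7.3. Conclusion

**Choice of paths.** Fix $z=(t_z,x_z)\in\partial Z$. Put $V_z=V(t_z)$ and take $\xi$ from Definition 2.1. For small $\tau$, set
$$a=t_z-\tau,\qquad b=t_z-\tau/2,\qquad x_0=x_z-\tau(v(z)+\xi),$$
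so that $(a,x_0)\in Z$. Let $\gamma(a)=x_0$, with $\dot\gamma=v+2\xi$ on $[a,b]$ and $\dot\gamma=v$ at other times. Then $\gamma(t_z)-x_z=o(\tau)$. Fix a small absolute $\epsilon_1>0$. For small $\tau$, the set
$$O_z=\{(t,x)\in Q:\ |t-t_z|<\tau/4,\ |x-\gamma(t)|<\epsilon_1V_z\tau/8\}$$
is a neighborhood of $z$.

We take $\tau\le(t_z-T_*)/4$ so small that the construction below stays in a compact subset of $\mathcal N\setminus\operatorname{supp}S$, on which $|V/V_z-1|\le\frac1{10}$ and $\tau|\nabla v|\le\frac12$.

Select a countable cover of $\partial Z$ by sets $O_z$, with finitely many $t_z$ in each compact time interval. Let $\Sigma_i$ be the corresponding graphs over $[a,b]$. After moving the starting points slightly, we may assume that the $\Sigma_i$ are disjoint. Indeed, the starting points whose graphs meet a given Lipschitz graph form a null set. Fix pairwise disjoint neighborhoods $\mathcal U_i$ of the $\Sigma_i$.

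**The new velocity.** Apply Lemma 7.2 successively, with $2\xi$ in place of $\xi$. Each time use the current velocity, the current stress and the path from $(a,x_0)$, and choose $r_i$ small in terms of all previous choices.

The $i$th insertion affects only a compact time interval, and it is arbitrarily small in $C^{1,\alpha/2}$ outside $\mathcal U_i$. We thus obtain a solution $(v',S')$ of (2.1), with $S'=S+\sum_iS_i^*$ and Hölder exponent $\alpha/2$. It satisfies $|v'-v|\le CV$. Outside $\bigcup_i\mathcal U_i$, the $C^1$ size of $v'-v$ is below any prescribed continuous positive function of time.

The maps $\Psi_i$ have disjoint supports and combine into one family $\Psi$. With arbitrarily small additional errors, Lemma 7.2(iii)–(iv) hold for $v'$, and $\partial_t\Psi+\nabla\Psi\,v=v'\circ\Psi$.

**The new energy.** We extend the $i$th family $G_t$ in both directions of time.

- Before $a$, use balls centered at $\gamma(t)$, in a short tube compactly contained in $Z$ and independent of $r_i$. The radius is first constant and then decreases linearly to $\rho r_i$. Take the tube so thin that the velocity of these balls differs from $v$ by at most $V_z$.
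- From $b$ until $t_z+\tau$, or until $T$ if that comes first, use
$$G_t(y)=\Psi_t\big(\gamma(t)+G_b(0)-\gamma(b)+(\rho r_i+\epsilon_1V_z(t-b))y\big).$$

The latter sets cover $O_z$, and their velocity satisfies $|g-v'|\le C\epsilon_1V_z\le V_z/4$. Round off the corners in time, enlarging $\sigma$ slightly. Throughout we have $|g-v'|\le CV$. Outside $Z$ we have
$$(g-v')\cdot n<V/2\quad\text{on }\partial G_t(B_1).\tag{7.8}$$

Let $\mathcal W_i=\int S_i^*:\nabla v'$, and choose a $C^1$ mass $m_i(t)$ as follows. While the radius is constant, $m_i$ grows from $0$ to $3C_1|\xi|^2r_i^3$. Afterwards $\dot m_i+\mathcal W_i<0$, with $m_i/(C_1|\xi|^2r_i^3)\in[1,4]$ until time $b$. Then $m_i$ decreases to zero at $t_z+\tau$. By Lemma 7.2(iv), this is possible for a large absolute $C_1$.

Lemma A.2 provides $(k_i,\varphi_i,D_i)$ solving (2.2) with $(v',S_i^*)$, and
$$|S^*_i|\le k_i/4,\qquad k_i\le CV^2,\qquad|\varphi_i|\le CVk_i .$$
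Outside $\mathcal U_i$, $k_i$ tends to zero with $r_i$. We have $D_i>0$ on $\{k_i>0\}$, except during the initial loading. That takes place in a fixed compact subset of $Z$, and there $D_i=O(r_i^3)$. Set
$$k'=k+\sum_ik_i,\qquad\varphi'=\varphi-(k\,\mathrm{Id}+S)(v'-v)+\sum_i\varphi_i,$$
$$D'=D+\operatorname{div}S\cdot(v'-v)+\sum_iD_i .$$
These satisfy (2.2). If the $r_i$ are small enough, then $D'\ge(1-\delta)D$ and $\sum_ik_i\le CV^2$. The other bounds and inclusions hold by construction.

A point of $\partial Z'$ lies on the lateral boundary or on the terminal face of one of the families $G_t$. On a lateral boundary, (7.8) gives the front condition with $\xi=V'n$, where $\max\{0,(g-v')\cdot n\}<V'<V/2$. In the interior of a terminal face, any small $\xi\ne0$ works. ∎

## 8. Convex integration: proof of Proposition 2.4

We use localized plane waves as in [DS1]. As in [Is2, DK], their third moment cancels the current.

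**Lemma 8.1.** *Let $\mathbf z=(v,p,R,\varphi)$ be continuous on $Z$, and let $\zeta\in C_c^\infty(Z;[0,1])$. Let $n\perp\xi$ be unit vectors, $\sigma,\delta>0$ and $\phi,c\in\mathbb R$. Put $\Lambda=\sqrt\sigma+2|\phi|/\sigma$. By adding to $\mathcal C(\mathbf z)$ a smooth null field supported in $\operatorname{supp}\zeta$, one obtains a state $\mathbf z'$ with $|\xi\cdot(v'-v)|\le\delta$ and, pointwise,*
$$\big|\mathbf z'-(v+\psi n,\ p,\ R-\zeta^2\sigma\,n\otimes n,\ \varphi-\zeta^2\phi n)\big|\le\delta+L\big(|\xi\cdot v-c|+|\xi\cdot Rn|\big).$$
*Here $|\psi|\le\Lambda$, and $L$ depends only on bounds for $\Lambda$, $c$ and $\mathbf z$ on $\operatorname{supp}\zeta$.*

*Proof.* Let $\mathcal K_c=\{(w,U,\mathcal E,\mathcal F):w\cdot\xi=0,\ U\xi=cw,\ \mathcal F\cdot\xi=c\mathcal E\}$. We claim that for every $A\in C_c^\infty(Z;\mathcal K_c)$ there is a null field
$$Ae^{i\lambda(\xi\cdot x-ct)}+O(\lambda^{-1})$$
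supported in $\operatorname{supp}A$. We only use this for supports in a coordinate chart. A Galilean transformation reduces the claim to $c=0$. Let $b=a(t,x)e^{i\lambda\xi\cdot x}$ and $\nabla^\perp=e\,\partial_\xi-\xi\,\partial_e$, with $e\perp\xi$. The following are null fields, and their leading terms span $\mathcal K_0$ as $e$ varies:
$$(i\lambda)^{-3}\big(\Delta\nabla^\perp b,\,-(\nabla\otimes\nabla^\perp+\nabla^\perp\otimes\nabla)\partial_tb,\,0,\,0\big),\qquad(i\lambda)^{-2}(0,\nabla^\perp\otimes\nabla^\perp b,0,0),$$
$$(i\lambda)^{-1}(0,0,\partial_\xi b,-\xi\,\partial_tb),\qquad(i\lambda)^{-1}(0,0,0,\nabla^\perp b).$$
This proves the claim.

Let $\psi(t,x,\cdot)$ be the periodic two-step function of zero mean whose values are the roots of $X^2-(2\phi/\sigma)X-\zeta^2\sigma$. Then
$$|\psi|\le\Lambda,\qquad\langle\psi^2\rangle=\zeta^2\sigma,\qquad\langle\psi^3\rangle=2\zeta^2\phi .$$
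Mollify in the periodic variable. Then $\psi$ is continuous, vanishes where $\zeta=0$, and has these moments up to a uniformly small error. Consider
$$A=\mathcal C(v+\psi n,\,p,\,R-\zeta^2\sigma\,n\otimes n,\,\varphi-\zeta^2\phi n)-\mathcal C(\mathbf z)=:(w,U,\mathcal E,\mathcal F).$$
By the moment identities, the mean of $A$ is arbitrarily small. A direct computation gives
$$w\cdot\xi=0,\qquad U\xi=(v\cdot\xi)w,\qquad\mathcal F\cdot\xi=(v\cdot\xi)\mathcal E+\psi\,\xi\cdot Rn .$$
Subtract the mean, project onto $\mathcal K_c$, and approximate uniformly by a trigonometric polynomial with smooth coefficients supported in $\operatorname{supp}\zeta$. Apply the claim to each mode, with $\lambda$ large. The estimate follows because $\mathcal C^{-1}$ is locally Lipschitz. ∎

**Lemma 8.2.** *Let $\mathbf z$ and $\rho,\delta>0$ be continuous on $Z$, with $2\rho\,\mathrm{Id}\le R\le6\rho\,\mathrm{Id}$. By adding a locally finite sum of smooth null fields compactly supported in $Z$, one obtains $\mathbf z'$ with*
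$$|R'-\rho\,\mathrm{Id}|+|\varphi'|+|p'-p|\le\delta,\qquad|v'-v|\le C(\rho^{1/2}+|\varphi|/\rho).$$

*Proof.* Take a locally finite partition $\sum\chi^2=1$ on $Z$, subordinate to Whitney-type cubes with absolutely bounded overlap. Choose the cubes so small that $\mathbf z$ and $\rho$ are nearly constant on each. We treat the cubes one at a time.

Let $n_1,n_2,n_3$ be an eigenbasis of the original $R-\rho\,\mathrm{Id}$ at the center of a cube. Let $\sigma_l\in[\rho,5\rho]$ be the eigenvalues, and let $\phi_l=\varphi\cdot n_l$ there. We perform three rounds, with $n=n_l$ and $\xi=n_{l+1}$, indices being taken modulo $3$.

At the start of each round, write $\chi^2=\sum\zeta^2$ as a finite sum with bounded overlap, such that the current $\xi\cdot v$ is nearly equal to a constant $c$ on each $\operatorname{supp}\zeta$. Apply Lemma 8.1 successively to these $\zeta$, with $(\sigma_l,\phi_l)$. During the round $\xi\cdot v$ changes arbitrarily little, so $|\xi\cdot v-c|$ stays small.

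At every moment, up to the errors already made and the oscillation of the original data on the cubes, the current stress is the original $R$, minus a multiple of $R-\rho\,\mathrm{Id}$, minus a matrix diagonal in the basis $n_l$. So $\xi\cdot Rn$ is as small as those errors.

Each point is affected by an absolutely bounded number of steps. Hence the constants $L$ are locally bounded independently of the partitions, and all errors can be made as small as we please. In total we subtract $R-\rho\,\mathrm{Id}$ from the stress and $\varphi$ from the current. ∎

To prove Proposition 2.4, put $\rho_j=4^{-j}k/6$. Apply Lemma 8.2 for $j=0,1,\dots$, with $\rho=\rho_j$ and $\delta=\min(\rho_{j+1},\rho_{j+1}^{3/2})$. Its hypothesis is reproduced at each stage. The first velocity increment is at most $C(k^{1/2}+|\varphi|/k)$, and the $j$th is at most $C2^{-j}k^{1/2}$. The states therefore converge uniformly to a continuous $(\hat v,\hat p,0,0)$ with the stated bounds.

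All intermediate states, including those inside a stage, differ from $\mathbf z$ by a bounded amount. The partial sums of the null fields are thus dominated by $C(1+|p|)\in L^1$. By dominated convergence their sum is a null field across $\partial Z$ as well. ∎

## Appendix A. Some technical lemmas

**Lemma A.1.** *Let $F$ be bounded and supported in a closed ellipsoid of diameter $r$. If $F$ is a scalar of zero mean, it is the divergence of a vector field. If $F$ is a vector field orthogonal to rigid motions, it is the divergence of a symmetric tensor. In both cases the solution has support in the ellipsoid, depends linearly on $F$, gains one derivative in Hölder spaces, and is bounded by $Cr\|F\|_{L^\infty}$. The constant depends only on the ratios of the semi-axes.*

*Proof.* By an affine change of variables we may assume that the ellipsoid is the unit ball. The scalar case is solved by Bogovskiĭ's operator. It is pseudodifferential of order $-1$ and preserves support in the ball [CM]. In the vector case, write $F_i=\partial_jT_{ij}$. The torque of $F$ vanishes, so the antisymmetric part of $T$ has zero mean. It equals $\partial_lB_{ijl}$, with $B_{ijl}=-B_{jil}$. The required tensor is $\frac12(T_{ij}+T_{ji})+\partial_l(B_{ilj}+B_{jli})$. ∎

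Fix a smooth, radially nonincreasing $\chi\ge0$ of integral $1$ which is positive exactly on $B_1$.

**Lemma A.2.** *Let $G_t$ be a $C^1$ family of embeddings of $\overline{B_1}$, with velocity $g$ and with Jacobian $J(t)$ independent of $y$. Put $\chi_t=J^{-1}\chi\circ G_t^{-1}$ and $k=m\chi_t$, where $m\ge0$ is $C^1$. Let $S$ be continuous and supported in $G_t(\overline{B_\sigma})$, $\sigma<1$, with $|S|\le k$. Assume that $G_t$ is affine, with bounded ratios of semi-axes, whenever $S(t)\not\equiv0$. Let $\mathcal W=\int S:\nabla v$. Then (2.2) holds with $D=-(\dot m+\mathcal W)\chi_t$ and a continuous $\varphi$ such that*
$$|\varphi|\le\Big(|g-v|+C_\sigma\operatorname{diam}G_t(B_1)\sup_{G_t(B_1)}|\nabla v|\Big)k .$$
*The second term is absent when $S(t)\equiv0$.*

*Proof.* We have $\partial_t\chi_t+\operatorname{div}(\chi_tg)=0$. It thus suffices to take $\varphi=k(g-v)+\varphi^1$, where
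$$\operatorname{div}\varphi^1=\mathcal W\chi_t-S:\nabla v .$$
The right side has zero mean and is bounded by $CmJ^{-1}\sup|\nabla v|$. Pull it back to $B_1$, and let $\chi^0$ be a radial bump of integral $1$ supported in $B_\sigma$. Since $\chi$ is nonincreasing, $\chi-\chi^0$ is the divergence of a radial field bounded by $C\chi$. What remains is supported in $\overline{B_\sigma}$, where $\chi$ is bounded below, and Lemma A.1 applies. ∎
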